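# Every open conformal surface is a properly embedded minimal surface in $\mathbb R^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every open surface with a conformal structure, orientable or not, admits a proper conformal minimal embedding into $\mathbb R^4$. This solves a problem of Alarcón, Forstnerič and López, the minimal surface analogue of the Forster–Bell–Narasimhan conjecture. The dimension is optimal.

## 1. Introduction

The approximation theory of conformal minimal surfaces [3, 4, 5, 7] produces immersions with any prescribed conformal structure. It produces embeddings by general position, which requires dimension at least five. In $\mathbb R^4$, transverse double points are stable. The best previous results on the embedding problem are the following.

- Every open Riemann surface admits a proper conformal minimal embedding into $\mathbb R^5$ (Alarcón, Forstnerič and López [3]). See [4] for nonorientable surfaces, and [9] for an embedded version of the Mittag-Leffler theorem of [7] in dimensions at least five.
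- Every open Riemann surface admits a proper *harmonic* embedding into $\mathbb R^4$ (Alarcón and López [8], improving on Greene and Wu [14]). These maps need not be conformal, so their images need not be minimal.
- Special Riemann surfaces, such as circle domains, embed properly and holomorphically in $\mathbb C^2$ (Forstnerič and Wold [12, 13]). Every open orientable surface does so for *some* complex structure [6].
- There is a properly embedded minimal Möbius strip in $\mathbb R^4$ [4].

Problem 1.3 of [3] asks whether every open Riemann surface admits a proper conformal minimal embedding into $\mathbb R^4$. In [4, Chapter 1] the question is posed for orientable and nonorientable surfaces, and is called a major open problem even without properness. We answer it in full.

**Theorem 1.1.** *Let $M$ be a connected noncompact surface without boundary, orientable or not, endowed with a conformal structure. Then there is a proper conformal minimal embedding $M\hookrightarrow\mathbb R^4$. It can be chosen so that three of its coordinates already form a proper map.*

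The theorem also answers [3, Problem 1.4], and the question in [8, Remark 1.4] of whether every open nonorientable Riemannian surface has a proper harmonic embedding into $\mathbb R^4$. It fails in $\mathbb R^3$ for the unit disc [17] and for every nonorientable surface. We make no claim about holomorphic embeddings into $\mathbb C^2$.

**Idea of the proof.** Write $X=(t,Y)\in\mathbb R\times\mathbb R^3$ and regard $t$ as time. We work with compact surfaces on which each boundary point is the strict maximum, within its time slice, of a linear function $n\cdot Y$.

To enlarge such a surface, we first prescribe a smooth embedded extension. We then move its failure to be holomorphic into thin strips lying at pairwise different times, and remove it there by complex rotations about the vectors $n$. These rotations are huge, but they preserve $n\cdot Y$ and so create no double points. They may, however, hide the other boundary points at the same times. To repair this we attach infinite rays to those points *before* rotating, and afterwards push the boundary far out along the rays.

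The rotations are López–Ros deformations [16]. The rays are inspired by the exposing of boundary points in [12]. We also use period domination as in [2], corrugations and convex integration [15], and the Möbius strip of [4].

## 2. Analytic tools

The orientation cover of a conformal surface is a possibly disconnected Riemann surface with an antiholomorphic involution $\mathfrak I$. A complex function or form "on the surface" means one on the cover with $\mathfrak I^*\alpha=\bar\alpha$. On an oriented open set this is an ordinary function or form, and real parts always descend. To *symmetrize* $\alpha$ is to replace it by $\frac12(\alpha+\overline{\mathfrak I^*\alpha})$.

The dot product on $\mathbb C^3$ is bilinear, and $\mathfrak g=\mathfrak{so}(3,\mathbb C)$. For $X=(t,Y)$ put $\vartheta=2\partial t$ and $\omega=2\partial Y$. Then $X$ is a conformal minimal immersion (CMI) exactly when these forms are holomorphic, $\omega\cdot\omega=-\vartheta^2$, and $\omega$ has no zeros. All our CMIs have $dY$ of rank two on a dense set. By analyticity, this property survives approximation.

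Near a regular point of $t$ there are *flat* conformal coordinates $z=t+iy$, with $y$ determined up to sign and translation. There $\omega=\phi\,dz$, and $\phi=Y_t-iY_y$ lies in $\mathcal Q=\{\phi\cdot\phi=-1\}$. Points of $\mathcal Q$ are written uniquely as
$$\phi=w-i\sqrt{1+|w|^2}\,\nu,\qquad \nu\in S^2,\quad w\in\mathbb R^3,\quad w\perp\nu. \tag{2.1}$$
Every smooth map $\phi$ into $\mathcal Q$ satisfies $\bar\partial\phi=B_\phi\phi$, where
$$B_\phi=\phi\,(\bar\partial\phi)^T-(\bar\partial\phi)\,\phi^T \tag{2.2}$$
is $\mathfrak g$-valued.

We use these classical facts about open Riemann surfaces [10, 11].

- Holomorphic vector bundles are trivial, and holomorphic 1-forms with prescribed periods exist.
- On relatively compact domains, $\bar\partial$ has a linear right inverse that is bounded in the sup norm.
- (Mergelyan–Bishop.) Suppose the complement of a compact set $K$ has no relatively compact component. Then continuous functions on $K$ that are holomorphic in its interior are uniform limits of global holomorphic functions. If $K$ consists of smooth domains and transversely attached smooth arcs, the same holds in the $C^1$ norm [10, Theorem 16].

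**Lemma 2.1.** *Let $S$ be an open conformal surface and $\Gamma\subset S'\Subset S$, where $\Gamma$ is a finite graph onto which $S$ deformation retracts. Let $B$ be a smooth $\mathfrak g$-valued $(0,1)$-form on $S$. Let $\omega$ be a continuous $\mathbb C^3$-valued $(1,0)$-form near $\Gamma$ such that $\operatorname{Re}\omega$ has rank two somewhere on each edge.*

*If a smooth $\mathfrak g$-valued form $B'$ is uniformly close to $B$, and $\omega'$ is uniformly close to $\omega$ on $\Gamma$, then there is a smooth map $g:S'\to SO(3,\mathbb C)$, uniformly close to $I$, such that*
$$\bar\partial g=B'g-gB \tag{2.3}$$
*and $\operatorname{Re}(g\omega')$ has the same periods on $\Gamma$ as $\operatorname{Re}\omega$.*

Note that (2.3) turns $\bar\partial\omega=B\wedge\omega$ into $\bar\partial(g\omega)=B'\wedge g\omega$.

*Proof.* By triviality of holomorphic bundles, the orientation cover carries an invertible matrix function $\gamma$ with $\bar\partial\gamma=B\gamma$. Put $\mathcal Dm=\bar\partial m-[B,m]$. Then $\mathcal D(\gamma m\gamma^{-1})=\gamma(\bar\partial m)\gamma^{-1}$. So $\mathcal D$ has a bounded right inverse $\mathcal S$ on $S'$, which we symmetrize.

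The Neumann series solves $g_1=I+\mathcal S((B'-B)g_1)$. The solution is close to $I$, satisfies (2.3), and is smooth by elliptic regularity. Since $B$ and $B'$ are skew, $m=g_1^Tg_1$ lies in the algebra $\ker\mathcal D$. Hence $g_2=g_1m^{-1/2}$ is orthogonal and satisfies (2.3).

Let $\mathcal K$ be the space of $\mathfrak g$-valued solutions of $\mathcal D\Xi=0$ on $S$. It is dense in the continuous $\mathfrak g$-valued functions on $\Gamma$: apply Mergelyan's theorem to $\gamma^{-1}\Xi\gamma$, conjugate back, take the skew part, and symmetrize.

At a rank-two point, the coefficient $v\in\mathbb C^3$ of $\omega$ is not a multiple of a real vector. Thus $\operatorname{Re}(\mathfrak gv)=\operatorname{Re}(v^\perp)=\mathbb R^3$. Using functions concentrated near such points, we see that $\Xi\mapsto[\operatorname{Re}(\Xi\omega)]$ maps a finite-dimensional subspace of $\mathcal K$ isomorphically onto $H^1(\Gamma,\mathbb R^3)$. The inverse function theorem gives a small $\Xi$ in this subspace for which $g=g_2e^\Xi$ has the required periods. ∎

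**Lemma 2.2.**

(a) *Let $(t,Y)$ be a CMI near a compact domain $D$. If a harmonic function $t'$ is close to $t$ near $D$, there is a CMI $(t',Y')$ close to $(t,Y)$ near $D$.*

(b) *Let $C_0$ be a finite disjoint union of compact piecewise smooth domains, and let $C$ be obtained by attaching disjoint smooth arcs to $C_0$ at one or both endpoints. Let $t$ be harmonic near $C$ and regular on the arcs. Suppose $(t,Y)$ is a CMI near $C_0$, and that $Y$ and $\omega$ extend smoothly along the arcs, with $\omega\cdot\omega=-\vartheta^2$ and $dY=\operatorname{Re}\omega$ along them. Then there are CMIs $(t,Y')$ near $C$ with $(Y',\omega')$ arbitrarily close to $(Y,\omega)$ on $C$ and near $C_0$.*

*Proof.* (a) Since $\omega$ has no zeros, there is a $\mathbb C^3$-valued holomorphic vector field $v$ with $v\cdot\omega=1$. Let $\lambda$ be the small quadratic differential solving $2\lambda+\lambda^2v\cdot v=\vartheta^2-\vartheta'^2$. Apply Lemma 2.1 with $B=B'=0$ and $\omega'=\omega+\lambda v$, and integrate.

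(b) Extend $\phi$ smoothly off the arcs so that $\bar\partial\phi$ vanishes on them, and rescale it to take values in $\mathcal Q$. Then $\bar\partial\omega=B\wedge\omega$, where $B$ is given by (2.2) and vanishes on $C$ and near $C_0$. Let $\chi$ be a cutoff equal to one near $C$, with support very close to $C$. Then $B'=(1-\chi)B$ is uniformly close to $B$. Apply Lemma 2.1 with $\omega'=\omega$ and a spine $\Gamma\subset C$ whose edges pass through generic interior points of $C_0$. The form $g\omega$ is holomorphic near $C$ and has exact real part. ∎

**Lemma 2.3.** *Let $K$ consist of smooth compact domains and transversely attached arcs in an open conformal surface $S$.*

(a) *Suppose $S\setminus K$ has no relatively compact component. A function that is harmonic near the domains and smooth on the arcs can be approximated by harmonic functions on $S$, uniformly near the domains and in $C^1$ on the arcs.*

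(b) *Suppose each arc is attached at one endpoint. A smooth embedding $K\to M$ that is conformal near the domains can be approximated in the same sense by conformal embeddings of neighborhoods of $K$.*

*Proof.* Enlarge the domains slightly and pass to orientation covers.

For (a), subtract a global harmonic function with the same conjugate periods on the domains. The remainder is the real part of a function to which the $C^1$ Mergelyan theorem applies. Then symmetrize.

For (b), embed the cover of $M$ as a closed complex curve in $\mathbb C^3$. Approximate in $C^1$, and project back by a holomorphic neighborhood retraction. This gives a holomorphic map $\iota_1$ close to $\mathfrak I\iota_1\mathfrak I$. Take the geodesic midpoint of these two maps with respect to an $\mathfrak I$-invariant holomorphic affine connection, which exists by averaging. The result is equivariant and holomorphic. It is $C^1$-close on $K$ to an embedding, so it embeds a neighborhood of $K$. ∎

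In the next lemma it is essential that $\mathcal T$ is chosen before $\delta$.

**Lemma 2.4.** *Let $\Pi=J\times(y_0,\infty)\subset\mathbb C$, with $J$ a bounded open interval. Let $a\in C_c^\infty(\Pi)$, $H>y_0$ and $\epsilon>0$. There are a finite set $\mathcal T\subset J$, avoiding any prescribed finite set, and a smooth function $a'$ on $\{y<H\}$, supported in $\Pi$ and with $|a'-a|<\epsilon$, having the following property. For every $\delta>0$ there is a smooth function $h$ on $\{y<H\}$, supported in $\Pi$, such that*
$$|h_{\bar z}-a'|<\delta,\qquad\text{and}\qquad |h|<\epsilon\ \text{ where }\operatorname{dist}(t,\mathcal T)\ge\delta .$$

*Proof.* Take a cutoff $\chi$ supported in $\Pi$ and equal to one on a closed half-strip $\Pi'$ whose interior contains $\operatorname{supp}a$. The Cauchy transform of $a$ is $f=\int f_s\,ds$, where, for $s\ne\operatorname{Re}z$,
$$f_s(z)=\frac1\pi\int\frac{a(s,v)\,dv}{z-s-iv}=\frac1{\pi i}\int a_v(s,v)\log(z-s-iv)\,dv .$$
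This formula and one more integration by parts show that $f_s(z)$ and $\partial_sf_s(z)$ are bounded for $s\neq\operatorname{Re}z$, locally uniformly in $z$. So Riemann sums $\tilde f=\sum_{s\in\mathcal T}c_sf_s$, which are holomorphic off finitely many vertical segments inside $\Pi'$, approximate $f$ uniformly on $\bar\Pi\cap\{y\le H\}$ off those segments. Fix a fine sum and put $a'=a+(f-\tilde f)\chi_{\bar z}$.

Given $\delta$, remove from the rectangle $\bar\Pi\cap\{y\le H\}$ open vertical channels of width less than $\delta$ which lie in $\Pi'$, contain the segments, and reach the top edge. The remaining compact set has connected complement. By Runge's theorem, $\tilde f$ is approximated on it by a polynomial $p$. Take $h=\chi(f-p)$. ∎

## 3. Exposed surfaces

**Convex domains.** Let $t$ be harmonic near a smooth compact connected domain $D$. We call $D$ *convex* (for $t$) if $dt\ne0$ on $bD$, the function $t|_{bD}$ is Morse, and each of its critical points is a strict local extremum of $t|_D$. This condition is $C^2$-open.

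These critical points are the *tips*, and the closed boundary arcs between consecutive tips are the *sides*. A side $e$ is parametrized by time as $b_e(\tau)$, $\tau\in I_e=t(e)$. The level curve through $b_e(\tau)$ has an outward direction. At a tip we define it by continuity, so the two sides meeting there give opposite directions.

**Labels.** A *labelling* assigns to each side the unit vectors
$$n_e(\tau)=\frac{(\cos s_e(\tau),\ \sin s_e(\tau),\ k(\tau))}{\sqrt{1+k(\tau)^2}},$$
where $k>0$ and $s_e\in(0,2\pi)$ are smooth functions on $\mathbb R$, and the $s_e(\tau)$ are pairwise distinct for every $\tau$. This orders the sides linearly. Outside a neighborhood of $t(D)$ we may change these functions freely, keeping the order.

At each time the labels lie on a circle in a plane missing the origin. Hence any three are linearly independent, and:

(L) For any set of consecutive sides there is $d\in\mathbb R^3$ with $n_e\cdot d>0$ for these sides and $n_e\cdot d<0$ for all others.

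**Cores.** Suppose that from each $b_e(\tau)$ a regular level arc runs into $D$ and ends at a point $c_e(\tau)$. Its flat length is to be continuous in $\tau$, and may be zero. We call this arc a *tail* and $c_e(\tau)$ an *end*. Suppose the tails, with their own ends removed, are pairwise disjoint and contain no ends. Their complement $C$ in $D$ is then a *core*. It is a compact deformation retract of $D$. The outward direction at an end is the direction of its tail. The domain $D$ is a core of itself.

**Definition.** Let $R\ge0$. A CMI $X=(t,Y)$ near a core $C$ is *$R$-exposed on $C$* if it is injective on $C$ and each vector $n=n_e(\tau)$ *exposes* the end $c=c_e(\tau)$. This means:

- (E1) $n\cdot Y$ has positive outward derivative at $c$ along the level curve;
- (E2) $n\cdot Y(c)>n\cdot Y(p)$ for all $p\in C\setminus\{c\}$ with $t(p)=\tau$;
- (E3) $n\cdot Y(c)>R$.

**Lemma 3.1.** *These conditions persist under small changes of the vectors $n$ and $C^1$-small changes of $Y$. If $C=D$, they also persist under $C^2$-small changes of $t$ and $D$.*

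*Proof.* Only (E2) needs an argument. Suppose it fails for pairs $(c_j,p_j)$ under perturbations tending to zero. By (E2) for the original map, after passing to a subsequence both points converge to the same end. They are then joined by a short level arc in the core, with $p_j$ on the inner side of $c_j$. This contradicts (E1). ∎

The proof uses neither harmonicity nor the special form of the labels.

Given an exposed map, we fix small closed spherical caps $\Lambda_e(\tau)$ centered at $n_e(\tau)$, all of whose elements expose $c_e(\tau)$. By (L) and a partition of unity, and after shrinking the caps, we also fix smooth unit vectors $d_e(\tau)$ with
$$n\cdot d_e(\tau)>0\ \text{ on }\Lambda_e(\tau),\qquad n\cdot d_e(\tau)<0\ \text{ on }\Lambda_f(\tau)\quad(f\ne e). \tag{3.1}$$

**Tame paths.** A path $\gamma(y)$ in $\mathbb R^3$ starting at $Y(c_e(\tau))$ is *tame* if, for some $\mu>0$:

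- (T1) $n\cdot\gamma'\ge\mu$ for all $n\in\Lambda_e(\tau)$;
- (T2) for each $f\ne e$ with $\tau\in I_f$ and each $n\in\Lambda_f(\tau)$, either $n\cdot\gamma'\le-\mu$ everywhere, or $n\cdot\gamma\le n\cdot Y(c_f(\tau))-\mu$ everywhere.

The images of short outward level arcs from the ends are tame, with a uniform $\mu$ by compactness. For (T2), use (E2) if $c_e(\tau)\ne c_f(\tau)$, and (E1) if these ends coincide.

**Turning.** A tame path with $\gamma'=-\operatorname{Im}\phi$, $\phi\in\mathcal Q$, can be prolonged as follows. In a short parameter interval, move the vector $\nu$ in (2.1) along the shortest arc to $d_e(\tau)$, and move $w$ to $0$ while keeping it bounded. Afterwards keep $\nu=d_e(\tau)$, with any $w$.

The prolonged path is tame. Indeed, a sign condition satisfied by both $\nu$ and $d_e(\tau)$ holds along the arc between them, the path hardly moves during the turn, and (3.1) applies after it. The construction can be done smoothly in $\tau$. By (3.1), tameness survives uniformly small changes of $\phi$ even if the prolongation is infinite.

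## 4. Extension from a core

**Proposition 4.1.** *Let $C$ be a core of a labelled convex domain $D\subset M$, and let $X$ be $R$-exposed on $C$. Suppose $n_e(\tau)\cdot Y(c_e(\tau))>R+1$ whenever the corresponding tail has length zero.*

*Then there are a labelled convex domain $D^*\subset M$, an $(R+1)$-exposed map $X^*=(t^*,Y^*)$ on $D^*$, and a conformal embedding $\iota:D\to D^*$ with $t^*\circ\iota=t$, such that:*

1. *$\iota$ is arbitrarily close to the inclusion, and $D^*$ lies in any prescribed neighborhood of $D$;*
2. *$D^*$ arises from $\iota(D)$ by pushing sides outward along level curves, away from the tips, and the order of the sides is unchanged;*
3. *$X^*\circ\iota$ is arbitrarily close to $X$ on $C$, and $|Y^*|>R$ on $D^*\setminus\iota(C)$.*

*Proof.* **Step 1: a smooth solution.** The union of the tails of a side $e$ has a neighborhood with a flat coordinate in which $y$ increases outward. In this chart the union is
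$$\{t\in I_e,\ \alpha_e(t)\le y\le\beta_e(t)\}.$$
Extend $\phi$ from a neighborhood of $C$ by turning in a thin layer just above the graph of $\alpha_e$. Beyond this layer, make $|w|$ very large. We obtain a smooth form $\omega_0$ near $D$, equal to $\omega$ near $C$, with $\omega_0\cdot\omega_0=-\vartheta^2$.

Integrating $\operatorname{Re}\omega_0$ along the tails gives tame paths. Their endpoints satisfy $n\cdot Y>R+1$ for $n\in\Lambda_e(\tau)$, provided the caps are small. This follows from the hypothesis for very short tails, and from the large speed for the others. All these properties, and exposedness on $C$, survive small changes of $\omega_0$ near $C$ and on the tail in question, as long as the form stays holomorphic with exact real part near $C$.

By (2.2), $\bar\partial\omega_0=B_0\wedge\omega_0$ with $B_0=0$ near $C$. Choose sets
$$Z_e=\{t\in I_e',\ y\ge\alpha_e(t)+\rho\},\qquad I'_e\Subset\operatorname{int}I_e,\quad\rho>0,$$
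whose interiors contain the support of $B_0$ near $D$. Their traces on a thin neighborhood of $D$ are closed and pairwise disjoint. Functions supported in $Z_e$ therefore extend by zero to this neighborhood. Fix a spine $\Gamma$ close to $C$ and disjoint from the $Z_e$, for use in Lemma 2.1.

**Step 2: separating the error in time.** Let $A(n)\in\mathfrak g$ be the map $v\mapsto n\times v$. Choose three distinct vectors $n_{ei}(\tau)$, $i=1,2,3$, on the circle of labels, very close to $n_e(\tau)$ and smooth in $\tau$. The matrices $A_{ei}=A(n_{ei})$ form a basis of $\mathfrak g$. So near $D$,
$$B_0=\sum_{e,i}a_{ei}\,A_{ei}(t)\,d\bar z,\qquad a_{ei}\in C_c^\infty(\operatorname{int}Z_e).$$
Take smooth 1-periodic bump functions $\rho_{ei}$ of mean one with pairwise disjoint supports. Let $p_{ei}$ be periodic with $p_{ei}'=1-\rho_{ei}$, and put
$$G=\exp\Big(-\frac2N\sum_{e,i}p_{ei}(Nt)\,a_{ei}\,A_{ei}(t)\Big).$$
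Write $G*B=GBG^{-1}+(\bar\partial G)G^{-1}$. Then $G=I+O(1/N)$, and
$$G*B_0=\sum_{e,i}\rho_{ei}(Nt)\,a_{ei}\,A_{ei}(t)\,d\bar z+O(1/N).$$
Freeze $n_{ei}(t)$ on each interval of the support of $\rho_{ei}(Nt)$. This gives
$$G*B_0=\sum_j a_j\,A(n_j)\,d\bar z+O(1/N).$$
Here $a_j$ is compactly supported in a half-strip $\Pi_j\subset Z_{e(j)}$ over a time interval $J_j$. The intervals $J_j$ have **pairwise disjoint closures**. The vector $n_j$ is constant, and lies in $\Lambda_{e(j)}(\tau)$ for $\tau\in J_j$.

Apply Lemma 2.4 to each $a_j$, with $\epsilon=1/N$ and $H$ above our neighborhood of $D$. We get functions $a_j'$ and finite sets $\mathcal T_j\subset J_j$ containing no time of a tip. Put $B_1=\sum_ja_j'A(n_j)\,d\bar z$. Then
$$G^{-1}*B_1=B_0+O(1/N).$$
Lemma 2.1 applies to this perturbation of the fixed form $B_0$, and gives a map $g$. The form $\omega_1=Gg\omega_0$ satisfies
$$\bar\partial\omega_1=B_1\wedge\omega_1,\qquad\omega_1\cdot\omega_1=-\vartheta^2 .$$
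Its real periods on $\Gamma$ vanish, and $\omega_1\to\omega_0$ uniformly as $N\to\infty$. Fix $N$ so large that $\omega_1$ has the properties in Step 1, even after multiplication by any $e^{-hA(n_j)}$ with $|h|<1/N$ on the tails.

**Step 3: attaching rays.** For each $j$, each $\tau\in\mathcal T_j$, and each side $f\neq e(j)$ with $\tau\in I_f$, attach to $D$ the ray
$$\{t=\tau,\ y\ge\beta_f(\tau)\}\cup\{\infty\}.$$
More precisely, use the flat coordinate of $f$ to glue a thin neighborhood of this compact arc in the Riemann sphere to a thin neighborhood of $D$. Use a separate sphere for each ray. We obtain an abstract open conformal surface $S$, which retracts onto $\Gamma$. Let $K\subset S$ be the union of $D$ and the rays. It is compact.

Near the tail leading to a ray, $B_1$ vanishes, because the $J_j$ are disjoint. Prolong this tame tail along the ray by turning, so that $\omega_1=-i\,d_f(\tau)\,dz$ near $\infty$. Extend $\omega_1$ off the rays as in Lemma 2.2(b). After shrinking $S$,
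$$\bar\partial\omega_1=(B_1+B_2)\wedge\omega_1$$
away from the points at infinity. Here $B_2$ is smooth on $S$, and vanishes on $K$, near $D$, and near those points.

By Lemma 2.3(b), choose a conformal embedding $\iota$ of a neighborhood of $K$ into $M$ which is close to the inclusion on $D$ and maps the rays to short arcs.

**Step 4: removing the error.** Choose a cutoff $\chi$ equal to one near $K$ such that $\chi B_2$ is very small. Then choose $\delta>0$ very small. In particular, the intervals $[\tau-2\delta,\tau+2\delta]$, $\tau\in\mathcal T_j$, are to be disjoint and contained in $J_j$. The half-strips
$$\{|t-\tau|\le2\delta,\ y\ge\beta_f(t)\} \tag{4.1}$$
around the rays are to lie in the open set where $\iota$ is defined and $\chi=1$. This is possible because these half-strips converge to the rays in the spherical metric as $\delta\to0$.

Let $h_j$ be the functions given by Lemma 2.4 for this $\delta$. The form
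$$B'=\sum_j\bar\partial h_j\,A(n_j)+(1-\chi)B_2$$
is as close to $B_1+B_2$ as we wish. Lemma 2.1 gives a corresponding map $g'$, as close to $I$ as we wish on a fixed neighborhood of $K$, including the points at infinity. Put
$$\hat\omega=\exp\Big(-\sum_jh_jA(n_j)\Big)\,g'\omega_1 .$$
The $h_j$ have disjoint supports, so $\hat\omega$ is holomorphic near $D$ and near the half-strips (4.1). It has no zeros, satisfies $\hat\omega\cdot\hat\omega=-\vartheta^2$, and has vanishing real periods. It integrates to a CMI $\hat X=(t,\hat Y)$ close to $X$ near $C$.

Call the tail of $e(j)$ at time $\tau$ *wild* if $\operatorname{dist}(\tau,\mathcal T_j)<\delta$. At each time at most one tail is wild. Every other tail is mapped to a tame path, together with its infinite prolongation if it meets one of the half-strips (4.1).

On a wild tail we have no bound for $h_j$. However, $n_j\cdot\hat\omega=n_j\cdot g'\omega_1$ there. So $n_j\cdot\hat Y$ still has positive derivative along the tail, and finishes above $R+1$.

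**Step 5: embeddedness and the new boundary.** Change $k$ and the $s_e$ slightly so that the new labels satisfy $n_e^*(\tau)\in\Lambda_e(\tau)$, and $n^*_{e(j)}=n_j$ on $J_j$.

Fix a time. Along the tail of any side $e$, prolonged where applicable, $n_e^*\cdot\hat Y$ increases strictly from its maximum on the slice of $C$. So the tail is embedded, its image meets that of $C$ only at its end, and $|\hat Y|>R$ on it.

Given two sides $e\ne f$, at least one of their tails is tame, say that of $f$. By (T2), $n_e^*\cdot\hat Y<n_e^*\cdot\hat Y(c_e)$ on the tail of $f$ with its end removed. Hence the two tails, with their ends removed, have disjoint images. Thus $\hat X$ is injective on the union of $D$ and the half-strips.

Now enlarge $D$ inside each half-strip by raising the graph of $\beta_f$. Use a smooth bump function supported in $|t-\tau|<2\delta$ and equal to a constant $H^*$ on $|t-\tau|\le\delta$. Call the resulting convex domain $\hat D$.

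The inequalities above show that $n_f^*$ exposes the boundary point of $\hat D$ on side $f$, at height greater than $R+1$, except possibly for the comparison with a wild tail of another side. At such a time, that boundary point has been raised by $H^*$. By (T1), its value of $n_f^*\cdot\hat Y$ tends to infinity with $H^*$. On the other hand, $\hat Y$ is already fixed and is bounded on $D$. So $\hat X$ is $(R+1)$-exposed on $\hat D$ for large $H^*$.

Take $D^*=\iota(\hat D)$ and $X^*=\hat X\circ\iota^{-1}$. ∎

## 5. Construction of cores

Let $D'$ be a labelled convex domain for $t$. Let $D\subset\operatorname{int}D'$ be a labelled convex domain for the same $t$, or the union of two such domains with disjoint time ranges. All labellings use the same function $k$. Let $X=(t,Y)$ be $R$-exposed on $D$, with caps $\Lambda_e$.

A *piece* at time $\tau$ is a component of $\{t=\tau\}\cap(D'\setminus\operatorname{int}D)$. It is *free* if it misses $D$. Its *sides* are the sides of $D'$ that it meets. A *cross* consists of four arcs, its prongs, issuing from a saddle. We assume:

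- (H1) The critical points in $D'\setminus D$ are nondegenerate saddles. Their times, and the times of the tips of $D$ and $D'$, are pairwise distinct.
- (H2) Each piece is a point, an arc or a cross, and meets $bD$ in at most one point. If the part of a piece issuing outward from $b_e(\tau)$ reaches the side $f$ of $D'$, then $n_f(\tau)\in\operatorname{int}\Lambda_e(\tau)$.
- (H3) The four sides of a free cross occur around its saddle in their cyclic order. In a nonfree cross, the prong opposite the one from $D$ reaches the middle one of the three sides.
- (H4) Let $K\ne K'$ be pieces at the same time, with $K$ free. If a side of $K'$ lies between two sides of $K$, then $K'$ is free and all its sides lie between the first and last sides of $K$.

**Proposition 5.1.** *Under these assumptions, $D'$ has a core $C\supset D$ that meets $bD'$ only at the tips, and there is an $R$-exposed map $(t,Y')$ on $C$ arbitrarily close to $X$ on $D$. Moreover, $|Y'|>R$ on $\overline{C\setminus D}$, and $n_f\cdot Y'>R+1$ at both tips of each side $f$ of $D'$.*

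At a saddle $o$, choose conformal coordinates with $t-t(o)=\pm\xi\eta$. For orthonormal $a,b\in\mathbb R^3$ and $P\in\mathbb R^3$, the formula
$$Y=P+\xi a+\eta b+\tfrac12(\xi^2-\eta^2)\,a\times b \tag{5.1}$$
defines a CMI $(t,Y)$.

Say that $\ell=\alpha\xi+\beta\eta$ *points east* if $\alpha>|\beta|$, and similarly for the other three directions. Let $Q_r=[-r,r]^2$. For $(\xi,\eta)\in Q_r$,
$$\ell(r,\xi\eta/r)-\ell(\xi,\eta)=(r-\xi)(\alpha-\beta\eta/r).$$
So a linear function pointing east satisfies (E1) and (E2) in $Q_r$ along the whole east edge. By rescaling and the argument of Lemma 3.1, we conclude:

(S) If $d(n\cdot Y)_o$ points east, then for all small $r$, every vector near $n$ satisfies (E1) and (E2) in $Q_r$ along the east edge. The same holds for the other directions.

**Lemma 5.2.** *For labels $n_i$ at one time, listed in order, put $\ell_i=n_i\cdot(\xi a+\eta b)$.*

(a) *Given four labels, one can choose $a,b$ so that $\ell_1,\dots,\ell_4$ point east, south, west and north.*

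(b) *Given three labels in a short arc, one can choose $a,b$ so that $\ell_1,\ell_2,\ell_3$ point east, south and west, and all $n_i\cdot b<0$.*

*Proof.* (a) The chords $n_1n_3$ and $n_2n_4$ meet at a point $m\ne0$. Project orthogonally to $m^\perp$. The images of $n_1,n_2$ are independent, and those of $n_3,n_4$ are negative multiples of them. Choose an orthonormal basis of $m^\perp$ in which the bisector of the first two images points southeast, with the image of $n_1$ on its eastern side.

(b) We have $0<n_1\cdot n_3<\min(n_1\cdot n_2,\,n_2\cdot n_3)$. Let $a$ be the unit vector along $(n_2\cdot n_3)n_1-(n_1\cdot n_2)n_3$. Then
$$n_1\cdot a>0=n_2\cdot a>n_3\cdot a .$$
Choose $b_0\perp n_1,n_3$ with $n_2\cdot b_0<0$, and let $b$ be the unit vector along $b_0-\epsilon n_2$ for small $\epsilon>0$. ∎

*Proof of Proposition 5.1.* **Step 1: saddles attached to $D$.** Consider a nonfree cross at time $\tau_0$, with saddle $o$. One prong $\sigma$ comes from $b_e(\tau_0)$, and the others reach sides $f_1<f_2<f_3$. By (H3), we can choose coordinates in which $\sigma$ comes from the north and the other prongs go east, south and west, respectively. When considering an end at time $\tau$, write $u_i=n_{f_i}(\tau)\cdot Y$.

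Near $o$ use (5.1), with $a,b$ from Lemma 5.2(b). Along $\sigma$, continue $\phi$ from $D$ by turning to the direction $d_e(\tau_0)$. Just before reaching a tiny disc around $o$, turn to the data of the model, whose direction is close to $-b$. Integration determines $P$.

All three $u_i$ have positive derivative along $\sigma$. The last turn and the tiny disc have arbitrarily small images. So on $\sigma$ we also have $n\cdot Y<n\cdot Y(b_{e'}(\tau_0))$ for every other side $e'$ present at that time and all $n\in\Lambda_{e'}(\tau_0)$.

Do this for all nonfree crosses and apply Lemma 2.2(b). We obtain an embedding, still denoted $(t,Y)$, of a neighborhood of the union of $D$ and the arcs $\sigma$, with the same strict inequalities.

For small $r$, add to $D$ the following sets at each such saddle:

- the square $Q_r$;
- for $|\lambda|\le r^2$, the level arc from side $e$ to the point $(\lambda/r,r)$;
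- for $r^2\le|\lambda|\le2r^2$, an initial part of that level arc, decreasing smoothly from the whole arc to a point as $|\lambda|$ increases.

Call the result $C_1$. We take $r$ so small that the intervals $|\tau-\tau_0|\le2r^2$ are disjoint and contain no other time listed in (H1). For a side $f$ whose piece meets $C_1$, let $c_f(\tau)$ be the first point of $C_1$ reached from $b_f(\tau)$.

We claim that $n_f(\tau)$ exposes $c_f(\tau)$ in $C_1$. For ends away from the added sets, this follows from (H2) and the inequalities on $\sigma$. For the others, fix a small disc $U$ around $o$, independent of $r$. On $U$ the derivatives of the $u_i$ satisfy the inequalities of Lemma 5.2(b). Hence, in $U\setminus\{o\}$:

1. $u_1$ increases along level curves, in the direction $(\xi,-\eta)$, where $\xi,\eta\ge0$;
2. $u_1<u_1(o)$ where $\xi\le0\le\eta$, and $u_1>u_1(o)$ on the east edge of $Q_r$;
3. $u_2<u_2(o)$ where $\eta\ge|\xi|$, and $u_2>u_2(o)$ on the south edge of $Q_r$.

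The mirror statements hold for $u_3$. Outside $U$, for small $r$, each $u_i$ increases along the added arcs and is less than $u_i(o)$ on the relevant slices of $C_1$.

Consider an end on the east edge. By (S), it satisfies (E1) and beats the other points of $Q_r$. It beats the incoming arc by statement 1 if $\lambda\ge0$, and by statement 2 if $\lambda<0$. It beats the rest of the slice because its value exceeds $u_1(o)$. The west edge is symmetric, and statement 3 handles the south edge.

Ends of shortened arcs with $\lambda>0$ belong to $f_1$. They are exposed because $u_1$ increases along the arc from the exposed point $b_e(\tau)$. The case $\lambda<0$ is symmetric. Finally, $u_i>R$ on all the added sets. This proves the claim.

**Step 2: placing the remaining pieces at one time.** Fix $\tau$. We assign a point $P_K\in\mathbb R^3$ to each piece $K$ that misses $C_1$, so that:

- for each side $f$ of $K$, the number $n_f\cdot P_K$ exceeds $R+1$, all the other numbers $n_f\cdot P_{K'}$, and the values of $n_f\cdot Y$ on the slice of $C_1$;
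- $n_g\cdot P_K<n_g\cdot Y(c_g)$ for each side $g$ whose piece meets $C_1$.

No such side $g$ lies between two sides of $K$. If the piece of $g$ is nonfree, this is (H4). Otherwise that piece meets a square from Step 1, and $g$ is one of its three sides $f_i$. Then $K$ persists with the same sides up to the time of that saddle, where (H4) applies.

Treat the pieces $K$ in order of decreasing distance between their first and last sides. By (H4), no side of an earlier piece lies between two sides of $K$. By (L), choose $d_K$ with $n_f\cdot d_K>0$ exactly for the sides from the first to the last side of $K$, and negative for the rest. Take $P_K$ to be a sufficiently large positive multiple of $d_K$.

At each free saddle, use (5.1) with $P=P_K$ and with $a,b$ from Lemma 5.2(a). By (H3), the coordinates can be chosen so that each $\ell_i$ points along the prong leading to its side. Add a small square $Q_r$ there, and call the enlarged set $C_2$. By (S), its ends are exposed. This remains true if we attach short diagonal segments at the corners, since their points are corners of slightly larger squares. The map is injective on $C_2$.

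**Step 3: connecting arcs.** The pieces missing $C_2$ are regular arcs or tips of $D'$. They form finitely many families parametrized by time. Each family terminates at tips of $D'$, or at pieces touching $C_2$ in a tip of $D$ or a corner of a square. In each family choose a smooth transverse arc that meets each member once and joins these terminal points. At corners, let it start along the diagonal. The union $C$ of $C_2$ and these arcs is a core of $D'$.

We first extend $Y$ smoothly along the arcs so that (E2) and (E3) hold, with the bound $R+1$ at the tips of $D'$. Near any given time such an extension exists: use the constants $P_K$ from Step 2, and on an arc just leaving $C_2$ use the CMI already defined near $C_2$. The required conditions are strict linear inequalities between values at equal times. So these local extensions can be patched by a partition of unity in $t$. We take only one member of the partition to be nonzero near the time range of each free square, and near each time at which an arc leaves $C_1$.

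It remains to supply $\phi$ along each arc $y=y(t)$. Let $n_\pm$ be the labels of the sides reached in the directions $\pm\partial_y$. In the notation (2.1), we need
$$n_+\cdot\nu>0>n_-\cdot\nu,\qquad \frac{dY}{dt}=w+y'\sqrt{1+|w|^2}\,\nu. \tag{5.2}$$
The first condition says that $\nu$ lies in an open lune. It defines a connected open subset of $\mathcal Q$.

The corresponding velocities in (5.2) have convex hull $\mathbb R^3$. Indeed, let $c\neq0$. The closed lune is connected and contains two antipodal points, so it contains some $\nu\perp c$. Taking a nearby $\nu$ in the open lune, and $w$ large and nearly parallel to $c$, shows that $c\cdot dY/dt$ is unbounded above.

One-dimensional convex integration [15, §2.4.1] therefore gives a solution of (5.2) that is uniformly close to our extension and unchanged near $C_2$. Explicitly, on each short subinterval one writes the mean velocity as an interior convex combination of finitely many allowed velocities. One lets $\phi$ stay at the corresponding values, moving quickly between them, and adjusts the waiting times to obtain the exact increment.

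Away from $C_2$, the inequalities involving points of the arcs have a uniform margin, so they persist. Condition (E1) on the arcs is part of (5.2), and (E2) separates each point of an arc from the rest of its slice. Lemma 2.2(b) and the argument of Lemma 3.1 complete the proof. ∎

## 6. Enlarging the domain

Call a labelled convex domain *ordered* if:

- on each boundary circle, $t$ attains its minimum at a single point, the *base tip*;
- the sides of each circle are consecutive, and their order is the order in which they are met going around the circle from its base tip.

This orders the boundary circles and orients each of them.

**Proposition 6.1.** *Let $X$ be $R$-exposed on an ordered domain $D\subset M$. Let $L\subset\operatorname{int}D$ be compact, with $|Y|>R$ on $D\setminus\operatorname{int}L$. Suppose $D^+\subset M$ is obtained from $D$ by adding one of the following:*

(a) *an annulus along each boundary circle, with $bD^+$ real analytic;*

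(b) *a band that splits into two a boundary circle having at least four tips;*

(c) *a band joining two consecutive circles, compatibly with their orientations;*

(d) *a Möbius strip, joined to $D$ by a band.*

*Then there is an ordered domain $D^*$, isotopic to $D^+$ within any prescribed neighborhood of $D^+$ and with $L\subset\operatorname{int}D^*$. It carries an $(R+1)$-exposed map $X^*$ that is arbitrarily close to $X$ on $L$ and satisfies $|Y^*|>R$ on $D^*\setminus\operatorname{int}L$.*

*In case (a), $D^*$ contains any prescribed compact subset of $\operatorname{int}D^+$, and each of its circles has at least four tips. In case (b), the two new circles are consecutive and carry the inherited orientations.*

*Proof.* In each case we construct a harmonic function $t'$ close to $t$ near $D$, and an ordered domain $D'$ for $t'$ satisfying (H1)–(H4). Lemmas 2.2(a) and 3.1 replace $X$ by an exposed map with first coordinate $t'$. Propositions 5.1 and 4.1 then give the result.

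Condition (H1) can always be achieved by a final small harmonic perturbation. This follows from Sard's theorem and the fact that harmonic functions realize arbitrary 1-jets at finitely many points. Small perturbations move the tips slightly, and we adjust any arcs attached to them accordingly.

**Case (a): the time function.** Take $D'=D^+$. We describe the construction in one annulus, and perform it in all of them simultaneously. Let $p_0,\dots,p_{2m-1}$ be the tips of its inner circle in order, starting at the base tip. The even ones are minima. Near the outer circle, choose a conformal coordinate $\zeta=re^{i\theta}$ with $D'=\{r\le1\}$ and with $\theta$ increasing in the direction of the inner circle.

Join $p_l$ to $e^{\pi il/m}$ by disjoint arcs $W_l$, transverse to $bD$ and radial near the outer circle. We call them *walls*. Extend $t$ along the walls with nonzero derivative, decreasing outward for even $l$ and increasing for odd $l$. Lemma 2.3(a) gives a harmonic approximation $t_1$ near $D'$ with the same monotonicity.

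On the outer circle put $F=t_1+\cos\theta+F_0$, where the constant $F_0$ makes $F$ positive. Extend $F$ holomorphically near the circle. Choose a nondecreasing cutoff $\chi(r)$, equal to one near $r=1$, and supported where $\operatorname{Re}F>0$ and the walls are radial. For a large odd multiple $N$ of $m$, set
$$\tilde t=t_1-\chi\operatorname{Re}(F\zeta^N).$$
As $N\to\infty$, the Laplacian of $\tilde t$ tends to zero with all its derivatives. Let $t'$ be the harmonic function with the boundary values of $\tilde t$. Then $t'-\tilde t\to0$ in $C^2(D')$. The function $t'$ extends harmonically across $bD'$, because its boundary values are real analytic.

Along $W_l$, the added term is $-(-1)^l\chi r^N\operatorname{Re}F$. For large $N$ it is monotone in the same direction as $t_1$. So $t'$ remains strictly monotone on each wall. On the outer circle,
$$t'_\theta=NF\sin N\theta+O(1),\qquad t'_{\theta\theta}=N^2F\cos N\theta+O(N),\qquad t'_r=-NF\cos N\theta+O(1).$$
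Hence $D'$ is convex, with $2N$ tips on this circle. Also,
$$t'=t_1-F\cos N\theta\ \ge\ -\cos\theta-F_0$$
on the circle, with equality at $\theta=0$. So $\theta=0$ is its unique minimum point.

Each wall ends near a tip of the same type as its starting point. Prolong it along the boundary to that tip and push it slightly inward, preserving strict monotonicity.

**Case (a): the hypotheses.** The walls cut the annulus into discs, one for each side $e$ of $D$, which we call cells. Number the sides $f$ of $D'$ in the cell of $e$ by $j=1,2,\dots$ in boundary order, and put $s_f=s_e+j\epsilon$ with $\epsilon>0$ small. Then $D'$ is ordered and $n_f\in\operatorname{int}\Lambda_e$.

The function $t'$ is strictly monotone on the arc formed by $e$ and its two walls. So a level branch issuing outward from $e$ stays in that cell and does not return to $D$. No level set in the annulus contains a closed curve. A contractible one is excluded by the maximum principle, and a noncontractible one would meet both $W_0$ and $W_1$, whose time ranges are disjoint. Together with (H1), this gives (H2). Planarity gives (H3).

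For (H4), suppose a side of $K'$ lies between two sides of a free piece $K$. Both pieces then lie in the same annulus.

If $K$ misses $W_0$, cut the annulus along $W_0$. The arc in $K$ joining its first and last sides separates $K'$ from $bD$, from $W_0$, and from the sides outside this range. This gives (H4).

If $K$ meets $W_0$, its time is earlier than every time on the inner circle. So $K'$ is free, and it misses $W_0$. Suppose $K'$ had a side outside the range of $K$. Then a side of $K$ would lie between two sides of $K'$. By the preceding paragraph, $K'$ would separate $K$ from $W_0$, a contradiction.

**Joining tips.** For the other cases we use the following observation. Suppose an arc with $dt\ne0$ along it runs from a maximum tip of one convex domain to a minimum tip of another. Attach a thin band along the arc, with edges transverse to the level curves, and smooth the corners. The result is convex. The two tips disappear, and their sides are concatenated in pairs.

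**Cases (b) and (c).** Slide the ends of the band to two minimum tips. In (b) take the base tip and another minimum tip. In (c) take the two base tips.

In the middle of the band put a round coordinate disc with $t=c+\xi\eta$. Choose $c$ so that its time range lies below $t(D)$. Join its two maximum tips to the chosen tips of $D$ by arcs running along the band, and extend $t$ monotonically along them. Approximate by Lemma 2.3(a), join the tips as above, and enlarge the resulting domain slightly to obtain $D'$. Its sides correspond to those of $D$, and we give them the same labels.

In (b), let the circle have sides $e_1,\dots,e_{2m}$, and let the second tip lie between $e_{2l}$ and $e_{2l+1}$. The new circles have sides $e_1,\dots,e_{2l}$ and $e_{2l+1},\dots,e_{2m}$. Their base tips are the minimum tips of the disc. The sides around the saddle are $e_1,e_{2l},e_{2l+1},e_{2m}$.

In (c), the new circle has sides $e_1,\dots,e_{2m},e'_1,\dots,e'_{2m'}$. The sides around the saddle are $e_1,e_{2m},e'_1,e'_{2m'}$. Perturb the boundary so that the tip between $e'_{2m'}$ and $e_1$ is the earlier of the two new tips.

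In both cases $D'$ is ordered, and (H2) and (H3) hold. At times in the range of a given circle of $D$, every free piece with sides from that circle joins two consecutive sides. At earlier times, only the sides prolonged from its base tip and from the other chosen tip are present. The pieces they bound are free, and their ranges are disjoint or nested by the lists above. This gives (H4).

**Case (d).** Choose a Möbius strip inside the added one, around its central curve, with conformal coordinates
$$\mathbb M=\{|\rho|\le\rho_0\}\big/\big((\rho,\theta)\sim(-\rho,\theta+\pi)\big).$$
On it use the following form of the example in [4]:
$$t=c-\tfrac12\cosh2\rho\cos2\theta,\qquad Y=\big(\sinh\rho\cos\theta,\ \sinh\rho\sin\theta,\ \tfrac12\cosh2\rho\sin2\theta\big).$$
Direct differentiation shows that this is a CMI. It is injective: $(Y_1,Y_2)$ determines a point off the central circle, and $(t,Y_3)$ determines a point on it. The strip is convex. Its sides $g_1,\dots,g_4$ are the four consecutive quadrants of the boundary $\rho=\rho_0$, $0\le\theta\le2\pi$.

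The horizontal unit vector at angle $(2i-1)\pi/4$ satisfies (E1) and (E2) along $g_i$. By symmetry it suffices to check $i=1$. We may take $\rho\ge0$. The function $u=\sinh\rho\cos(\theta-\pi/4)$ is positive on $g_1$, and
$$2u^2=\sinh^2\!\rho\,(1+\sin2\theta).$$
On a level set of $t$, the quantity $|\sin2\theta|$ is a nondecreasing function of $\rho$. This gives (E2). Along $g_1$, the outward level direction is $(\dot\rho,\dot\theta)=(\cosh2\rho\sin2\theta,\ \sinh2\rho\cos2\theta)$. The derivative of $2u^2$ in this direction is
$$\sinh2\rho\,\big(\cosh2\rho\,\sin2\theta\,(1+\sin2\theta)+2\sinh^2\!\rho\,\cos^22\theta\big)>0,$$
which gives (E1).

By Lemma 3.1, labels with these angles and a small constant $k>0$ also work. Translating $Y$ far in the direction $(0,0,1)$ gives (E3). Perturb the boundary so that the tip at $\theta=0$ is the unique minimum, and choose $c$ so that $t(\mathbb M)$ lies below $t(D)$.

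Slide the band so that it joins the tip $\theta=\pi/2$ to the base tip of the circle of $D$, whose sides are $e_1,\dots,e_{2m}$. Replacing the coordinate $\theta$ by $\pi-\theta$ at the outset if necessary, we may assume that the band concatenates $g_1$ with $e_1$, and $e_{2m}$ with $g_2$. Extend $t$ monotonically along the band's central arc, approximate, join the tips, and enlarge slightly as before.

The new circle has sides $e_1,\dots,e_{2m},g_3,g_4$, in order from its base tip. Label $D'$ so that the labels agree with the old ones near $t(D)$, and with those of the strip near $t(\mathbb M)$. This is possible because the two time ranges are disjoint and the orders agree.

There are no saddles in $D'\setminus(D\cup\mathbb M)$. No side between the two sides of a free piece is present at the time of that piece. So (H1)–(H4) hold with $D\cup\mathbb M$ in place of $D$, and we apply Proposition 5.1 to this union. ∎

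## 7. Proof of Theorem 1.1

Choose a canonical exhaustion $M_0\Subset M_1\Subset\cdots$ of $M$ [1]. That is, the $M_j$ are connected compact domains, $M_0$ is a disc, and every component of $M\setminus M_j$ has noncompact closure and connected boundary. We take the boundaries real analytic.

Each component of $M_{j+1}\setminus\operatorname{int}M_j$ meets $M_j$ in one circle. By the classification of surfaces, it is built from an annulus by successively attaching, along single circles, pairs of pants, two-holed tori and two-holed projective planes. These attachments are realized by Proposition 6.1 as follows:

- a pair of pants by (b);
- a two-holed torus by (b), followed by (c) for the two new circles;
- a two-holed projective plane by (d).

Before using (b), we use (a) with thin annuli to obtain at least four tips.

To start, take a small coordinate disc $\{|x+iy|\le r\}$ in $M_0$, with $t=x$. Give its lower and upper sides constant labels $n_1,n_2$. Choose orthonormal vectors $d,a,b$ with $n_1\cdot d<0<n_2\cdot d$, and put
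$$Y=(0,0,\lambda)+y\,d+(x^2-y^2)\,a+2xy\,b .$$
For small $r$ and large $\lambda$, this is a $0$-exposed CMI on an ordered domain.

We now construct ordered domains $D_j$ and $j$-exposed maps $X_j=(t_j,Y_j)$ on them, for $j\ge1$. We require that $M_{j-1}\subset\operatorname{int}D_j$, and that $D_j$ be isotopic to $M_j$ inside $\operatorname{int}M_{j+1}$. The pair $(D_1,X_1)$ is obtained from the initial disc by finitely many applications of Proposition 6.1, the last of type (a) with $D^+=M_1$.

Given $(D_j,X_j)$, condition (E3) gives $|Y_j|>j$ on $bD_j$. Choose a compact set $L_j\subset\operatorname{int}D_j$ whose interior contains $M_{j-1}$, the previous set $L_{j-1}$, and $\{|Y_j|\le j\}$. Here $L_0=\varnothing$. Apply Proposition 6.1 finitely many times with $L=L_j$ and $R=j$, ending with (a) and $D^+=M_{j+1}$. For any prescribed $\epsilon_j>0$, this gives $(D_{j+1},X_{j+1})$ with
$$|X_{j+1}-X_j|<\epsilon_j\ \text{ on }L_j,\qquad |Y_{j+1}|>j\ \text{ on }D_{j+1}\setminus\operatorname{int}L_j .$$

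Choose $\epsilon_1<1/2$ and $\epsilon_j<\epsilon_{j-1}/2$. Take $\epsilon_j$ also so small that every harmonic map within $2\epsilon_j$ of $X_j$ on $L_j$ is an embedding on $L_{j-1}$. This is possible by interior derivative estimates.

The sequence $X_j$ converges on compact sets to a conformal harmonic map $X=(t,Y):M\to\mathbb R^4$. It is an embedding on every $L_j$, so it is an injective conformal minimal immersion. Moreover, $|Y|>j-1$ on $L_{j+1}\setminus L_j$ for every $j$. Hence $Y$ is proper, and $X$ is a proper embedding. ∎

## References

1. L. Ahlfors and L. Sario, *Riemann Surfaces*, Princeton University Press, 1960.
2. A. Alarcón and F. Forstnerič, Null curves and directed immersions of open Riemann surfaces, *Invent. Math.* 196 (2014).
3. A. Alarcón, F. Forstnerič and F. J. López, Embedded minimal surfaces in $\mathbb R^n$, *Math. Z.* 283 (2016); arXiv:1409.6901.
4. A. Alarcón, F. Forstnerič and F. J. López, New complex analytic methods in the study of non-orientable minimal surfaces in $\mathbb R^n$, *Mem. Amer. Math. Soc.* 264 (2020); arXiv:1603.01691.
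5. A. Alarcón and F. J. López, Minimal surfaces in $\mathbb R^3$ properly projecting into $\mathbb R^2$, *J. Differential Geom.* 90 (2012).
6. A. Alarcón and F. J. López, Proper holomorphic embeddings of Riemann surfaces with arbitrary topology into $\mathbb C^2$, *J. Geom. Anal.* 23 (2013); arXiv:1104.1893.
7. A. Alarcón and F. J. López, Algebraic approximation and the Mittag-Leffler theorem for minimal surfaces, *Anal. PDE* 15 (2022); arXiv:1906.01915.
8. A. Alarcón and F. J. López, Proper harmonic embeddings of open Riemann surfaces into $\mathbb R^4$, arXiv:2206.03566.
9. A. Alarcón and T. Vrhovnik, The Mittag-Leffler theorem for proper minimal surfaces and directed meromorphic curves, arXiv:2411.16268.
10. J. E. Fornæss, F. Forstnerič and E. F. Wold, Holomorphic approximation: the legacy of Weierstrass, Runge, Oka–Weil, and Mergelyan, in *Advancements in Complex Analysis*, Springer, 2020.
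11. O. Forster, *Lectures on Riemann Surfaces*, Springer, 1981.
12. F. Forstnerič and E. F. Wold, Bordered Riemann surfaces in $\mathbb C^2$, *J. Math. Pures Appl.* 91 (2009).
13. F. Forstnerič and E. F. Wold, Embeddings of infinitely connected planar domains into $\mathbb C^2$, *Anal. PDE* 6 (2013); arXiv:1110.5354.
14. R. E. Greene and H. Wu, Embedding of open Riemannian manifolds by harmonic functions, *Ann. Inst. Fourier* 25 (1975).
15. M. Gromov, *Partial Differential Relations*, Springer, 1986.
16. F. J. López and A. Ros, On embedded complete minimal surfaces of genus zero, *J. Differential Geom.* 33 (1991).
17. W. H. Meeks III and H. Rosenberg, The uniqueness of the helicoid, *Ann. of Math.* 161 (2005).
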